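\documentclass[12pt]{amsart}

\usepackage{amssymb}
\usepackage{mathtools}
\usepackage{enumerate}
\usepackage{fullpage}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}

\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\numberwithin{equation}{section}

\newcommand{\cD}{{\mathcal D}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\fB}{{\mathfrak B}}
\newcommand{\fV}{{\mathfrak V}}
\newcommand{\fW}{{\mathfrak W}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\M}{{\mathbb M}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\ol}{\overline}

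\begin{document}

\title[Envelopes and nc biholomorphisms]{Envelopes and biholomorphisms of noncommutative varieties and matrix convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study biholomorphisms between noncommutative (nc) sets that are cut out by a norm inequality $\|\delta(X)\|<1$, possibly together with equations.
This class contains the subvarieties of all nc operator balls, the polynomial polyhedra, and the open matrix convex sets.
We show that every such set has a canonical envelope, which is the nc unit ball of a ternary ring of operators.
The map into the envelope is obtained from $\delta$ by a M\"obius transformation followed by a ternary homomorphism, and every nc biholomorphism extends uniquely to a M\"obius map between the envelopes.

For varieties $\fV$ in arbitrary finite dimensional operator balls, homogeneous or not, this identifies M\"obius equivalence in the envelope as the complete invariant of $H^\infty(\fV)$ under weak-$*$ continuous completely isometric isomorphism.

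For matrix convex domains without complex lines, we deduce that every nc biholomorphism is, up to affine maps, of the form $X\mapsto X(1-X)^{-1}$ for some associative product on $\C^d$, and we describe all pairs of biholomorphic domains.
The case of free spectrahedra proves a conjecture of Augat, Helton, Klep and McCullough.
We also show that biholomorphisms between bounded polynomial polyhedra are algebraic, and we determine which of these polyhedra can be mapped onto a matrix convex domain.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Historical Background and Motivation}

In classical function theory, biholomorphic maps are plentiful.
Any two bounded convex domains in the plane are conformally equivalent, and in every dimension a small holomorphic perturbation of the identity takes the ball onto another convex domain.
A noncommutative (nc) map has to act on tuples of matrices of all sizes at once, and there is much evidence that this forces biholomorphisms to be linear fractional.
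The evidence comes from two lines of research.

The first is the isomorphism problem for algebras of bounded nc functions.
Davidson, Ramsey and Shalit \cite{DRS15} proved that the multiplier algebra of a subvariety of the Euclidean ball, as an operator algebra, determines the variety up to an automorphism of the ball.
Salomon, Shalit and Shamovich \cite{SSS} took up the corresponding problem for subvarieties $\fV$ of the nc row ball $\fB_d$.
They proved that weak-$*$ continuous completely isometric isomorphisms between the algebras $H^\infty(\fV)$ come from nc biholomorphisms.
They showed that a biholomorphism between homogeneous varieties is the restriction of a M\"obius automorphism, and conjectured that homogeneity is not needed.
This was confirmed by Shamovich \cite{Sha18} for varieties with a scalar point, and by Belinschi and Shamovich \cite{BS} in general.

Sampat and Shalit \cite{SaSh1,SaSh2} replaced the row ball by the nc unit ball of any finite dimensional operator space.
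They obtained an extension theorem for biholomorphisms when the varieties are homogeneous and the operator spaces are injective, and showed that it can fail without homogeneity.
Scherer, Shalit, Shamovich and Suryawanshi \cite{SSSS} have since treated bounded and completely bounded isomorphisms in this generality, with a reduction to linear maps for homogeneous varieties.
These results leave open what a biholomorphism between general varieties looks like.

The second line concerns convexity.
Helton and McCullough \cite{HM12} proved that a bounded convex free basic semialgebraic set is a {\em free spectrahedron}, that is, the set of matrix solutions of a linear matrix inequality.
It is then natural to ask what can be made convex by an nc change of variables, and in how many ways; see \cite{HKM11,HKMS}.
Augat, Helton, Klep and McCullough \cite{AHKM} attached to each $d$-dimensional associative algebra a birational map, which they called {\em convexotonic}, together with pairs of free spectrahedra that it identifies.
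They conjectured that, up to affine maps, there are no other biholomorphisms between bounded free spectrahedra \cite[Section 1]{AHKM}.
They proved this under genericity hypotheses on the two pencils, for maps that continue analytically past the boundary.
Helton, Klep, McCullough and Vol\v{c}i\v{c} \cite{HKMV} settled the case in which one of the spectrahedra is a ball, and automorphisms of certain Reinhardt spectrahedra were determined in \cite{McT}.
To our knowledge, the conjecture has remained open in general.

In this paper we show that both problems are governed by one theorem.
Call a strictly contractive, operator valued nc function $\delta$ on an nc set $\Omega$ a {\em defining function} if a point similar to a point of $\Omega$ belongs to $\Omega$ as soon as $\delta$ is a strict contraction there.
An {\em envelope} of $\Omega$ is a defining function $j$, with values in the nc ball $\fB_\cI$ of an injective ternary ring of operators $\cI$, such that the identity is the only nc self-map of $\fB_\cI$ that fixes $j(\Omega)$ pointwise.

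\begin{thm*}[Theorems \ref{thm:existence} and \ref{thm:main}]
Every nc set $\Omega$ with a defining function $\delta$ has an envelope of the form
\[
j=\pi\circ m\circ\delta ,
\]
where $m$ is a M\"obius transformation and $\pi$ is a ternary homomorphism.
If $G:\Omega\to\Omega'$ is an nc biholomorphism and $j'$ is an envelope of $\Omega'$, then there is a unique M\"obius map $\varphi$ such that $j'\circ G=\varphi\circ j$.
\end{thm*}

The homomorphism $\pi$ discards the redundant part of the inequality $\|\delta(X)\|<1$, and every biholomorphism is linear fractional in what remains.
Nothing is assumed about homogeneity, scalar points or boundary behavior.
For varieties we obtain the following form of the conjecture from \cite{SSS}, which is valid in every operator ball.

\begin{thm*}[Theorem \ref{thm:iso}]
Let $\fV$ and $\fW$ be nc varieties in finite dimensional operator balls.
There is a weak-$*$ continuous completely isometric isomorphism of $H^\infty(\fV)$ onto $H^\infty(\fW)$ if and only if some M\"obius map between the envelopes takes $\fW$ onto $\fV$.
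Every such isomorphism is composition with a map of this kind.
\end{thm*}

Our principal application is to convex sets.
For a $d$-tuple $A$ of operators, put $\Lambda_A(X)=\sum_i X_i\otimes A_i$, and let $\cD_A$ be the set of all $X$ for which $1+\Lambda_A(X)+\Lambda_A(X)^*$ is positive and invertible.

\begin{thm*}[Theorem \ref{thm:convex} and Proposition \ref{prop:converse}]
Let $f:\Omega\to\Omega'$ be an nc biholomorphism between matrix convex domains without complex lines, normalized so that $f(0)=0$ and $Df(0)=\id$.
Then there are a tuple $A$, a unitary $U$ and an associative product $*$ on $\C^d$ such that
\[
\Omega=\cD_A,\qquad \Omega'=\cD_{UA},\qquad \Lambda_A(x)(U-1)\Lambda_A(y)=\Lambda_A(x*y),
\]
and $f(X)=X*(1-X)^{-1}$.
Conversely, all such data give rise to a biholomorphism.
If either domain is a free spectrahedron, then $A$ and $U$ may be taken to be matrices.
\end{thm*}

This proves the conjecture of \cite{AHKM}, and extends it to matrix convex domains that need not be bounded or semialgebraic.
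As a consequence, we classify the algebras of continuous nc functions on bounded matrix convex domains (Theorem \ref{thm:cont}).
We also prove that biholomorphisms between bounded polynomial polyhedra are algebraic, and we give a necessary and sufficient condition for such a polyhedron to be biholomorphic to a matrix convex domain (Theorems \ref{thm:algebraic} and \ref{thm:convexify}).

The method has several ancestors.
The envelope is a nonlinear counterpart of Hamana's injective and triple envelopes \cite{Ham79,Ham99}, and we construct it by the compact semigroup argument known from the linear theory \cite{Ham11}.
The part of Arveson's extension theorem is played by the nc extension theorem of Agler and McCarthy \cite{AM15} and Ball, Marx and Vinnikov \cite{BMV}.
Self-maps of the ball that fix a variety were used in \cite{BS,DRS15,SSS,Sha18}.
Lemma \ref{lem:mult} is related to the structure theorem for nc ball maps in \cite{HKMS}, and products of the form $xcy$ are familiar from the quasi-multipliers of Kaneda and Paulsen \cite{KP}.

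\subsection{Readers' Guide}

Section \ref{sec:prelim} fixes notation and collects standard facts.
Section \ref{sec:defining} introduces defining functions, and includes a proof of the extension theorem in the form that we need.
Section \ref{sec:envelope} is the core of the paper: there we construct the envelope and prove that it is unique.

The remaining sections are applications.
Section \ref{sec:varieties} deals with varieties, and ends with two examples showing that the ambient ball may have to be either cut down or enlarged.
Section \ref{sec:convex}, which does not depend on Section \ref{sec:varieties}, treats matrix convex domains.
Their algebras are classified in Section \ref{sec:continuous}, and Section \ref{sec:poly} is devoted to polynomial polyhedra.

\section{Preliminaries}\label{sec:prelim}

\subsection{Noncommutative sets and noncommutative maps}

For a vector space $V$ let $\M(V)=\sqcup_{n\geq1}M_n(V)$, and write $\M_d=\M(\C^d)$; throughout, $d<\infty$.
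An {\em nc set} is a nonempty subset $\Omega\subseteq\M(V)$ closed under direct sums.
We write $\Omega(n)=\Omega\cap M_n(V)$, and call the elements of $\Omega(1)$ {\em scalar points}.
Topological notions refer to each level separately, but {\em bounded} means bounded uniformly over all levels.

A map $f:\Omega\to\M(W)$ is an {\em nc map} if it preserves levels and direct sums, and if $f(S^{-1}XS)=S^{-1}f(X)S$ whenever $S$ is an invertible scalar matrix and $X,S^{-1}XS\in\Omega$.
An {\em nc biholomorphism} is a bijective nc map whose inverse is an nc map.

We use the following facts from \cite[Chapters 2 and 7]{KVV}.
A bounded nc map $f$ on an open nc set over an operator space, with values over an operator space, is holomorphic at every level.
It takes a block upper triangular point with diagonal blocks $X,Y\in\Omega$ to a block upper triangular point with diagonal blocks $f(X),f(Y)$.
If $x$ is a scalar point and $Df(x)$ is the derivative at level one, then the derivative at $I_n\otimes x$ is $Df(x)$ applied entrywise.

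Linear maps will always be applied to matrices entrywise.
When working in $M_n(B(H))$, we write $S$ for $S\otimes 1$ if $S\in M_n$, and $a$ for $I_n\otimes a$ if $a\in B(H)$.
The notation $T>0$ means that $T$ is positive and invertible.

The {\em nc unit ball} of an operator space $E$ is
\[
\fB_E=\{X\in\M(E):\|X\|<1\},
\]
and we abbreviate $\fB(H)=\fB_{B(H)}$.

\begin{lem}\label{lem:basic}
Let $E$ and $F$ be operator spaces, and let $\Phi:\fB_E\to\M(F)$ be an nc map with $\|\Phi(X)\|\leq1$ for all $X$.
\begin{enumerate}
\item If $\|\Phi(X_0)\|<1$ for some $X_0$, then $\Phi(\fB_E)\subseteq\fB_F$.
\item If $\Phi(0)=0$, then $\|\Phi(X)\|\leq\|X\|$ and $D\Phi(0)$ is completely contractive.
\item If $F=E$, $\Phi(0)=0$ and $D\Phi(0)=\id$, then $\Phi=\id$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that $\|\Phi(X)\|=1$.
After passing to direct sums of copies, $X$ and $X_0$ have the same size.
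Choose a norm one functional $\lambda$ with $\lambda(\Phi(X))=1$.
By the maximum principle $\lambda\circ\Phi$ is constant on this level, so $\|\Phi(X_0)\|=1$.
This proves (1).
Parts (2) and (3) are the Schwarz lemma and Cartan's uniqueness theorem for the unit ball of a Banach space, applied at each level.
\end{proof}

\subsection{Ternary rings of operators and M\"obius maps}

A {\em ternary ring of operators} (TRO) is a closed subspace $Z\subseteq B(K,H)$ such that $xy^*z\in Z$ for all $x,y,z\in Z$.
It is {\em nondegenerate} if $ZK$ and $Z^*H$ span dense subspaces of $H$ and $K$; this can always be arranged by restriction.
A {\em ternary homomorphism} is a linear map that preserves the product $xy^*z$.
An operator space $E\subseteq B(H)$ is {\em injective} if it is the range of a completely contractive idempotent on $B(H)$; this does not depend on the embedding.
We need the following standard results.

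\begin{enumerate}[(T1)]
\item Every injective operator space is completely isometric to a TRO \cite[Section 4.4]{BLM}.
A finite dimensional TRO is isomorphic to a direct sum of spaces of rectangular matrices.
\item A linear bijection between TROs is completely isometric if and only if it is a ternary isomorphism \cite[Sections 4.4 and 8.3]{BLM}.
\item Every complete contraction $B(H)\to B(K_0,H_0)$ has the form $t\mapsto V^*\rho(t)W$, where $\rho$ is a unital $*$-representation and $V,W$ are contractions \cite[Chapter 8]{Paulsen}.
\end{enumerate}

Let $Z$ be a TRO, and let $a\in Z$ with $\|a\|<1$.
The {\em M\"obius transformation}
\[
m_a(X)=a+(1-aa^*)^{1/2}X(1+a^*X)^{-1}(1-a^*a)^{1/2}
\]
is an nc biholomorphism of $\fB_Z$ onto itself, with inverse $m_{-a}$ \cite{Harris}.
A {\em M\"obius map} between the balls of two TROs is a map $m_b\circ\theta$, where $\theta$ is a ternary isomorphism.
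The next lemma is well known.

\begin{lem}\label{lem:mobius}
Every nc biholomorphism $\varphi:\fB_Z\to\fB_{Z'}$ between balls of TROs is a M\"obius map.
If $\varphi(0)=0$, then $\varphi$ is a ternary isomorphism.
\end{lem}

\begin{proof}
After composing with $m_{-\varphi(0)}$, we may assume that $\varphi(0)=0$.
By Lemma \ref{lem:basic}(2), applied to $\varphi$ and to $\varphi^{-1}$, the map $\theta=D\varphi(0)$ is a surjective complete isometry.
By Lemma \ref{lem:basic}(3), $\theta^{-1}\circ\varphi=\id$.
Now use (T2).
\end{proof}

If $\delta$ is an nc map with values in $\M(B(K,H))$, then $Z(\delta)$ denotes the TRO generated by all the matrix entries of all the values of $\delta$.

\section{Defining functions and the extension property}\label{sec:defining}

\begin{dfn}
An nc map $\delta:\Omega\to\fB_E$ is a {\em defining function} for the nc set $\Omega$ if, for all $X\in\Omega(n)$ and all invertible $S\in M_n$,
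\[
\|S^{-1}\delta(X)S\|<1\quad\Longrightarrow\quad S^{-1}XS\in\Omega .
\]
\end{dfn}

This property is not affected when $E$ is replaced by a larger operator space.
In particular, we may always take $E=B(H)$.

An {\em nc variety} in $\fB_E$ is the joint zero set, assumed nonempty, of a family of bounded nc maps $\fB_E\to\M_1$.
The inclusion of a variety in $\fB_E$ is a defining function.
Further examples appear in Sections \ref{sec:convex} and \ref{sec:poly}.

\begin{lem}\label{lem:stable}
Let $\delta:\Omega\to\fB_E$ be a defining function.
\begin{enumerate}
\item If $G:\Omega_0\to\Omega$ is an nc biholomorphism, then $\delta\circ G$ is a defining function for $\Omega_0$.
\item If $\delta=\Psi\circ j$ for nc maps $j:\Omega\to\fB_F$ and $\Psi:\fB_F\to\fB_E$, then $j$ is a defining function for $\Omega$.
\end{enumerate}
\end{lem}

\begin{proof}
If $\|S^{-1}\delta(G(X))S\|<1$, then $S^{-1}G(X)S\in\Omega$, and $G^{-1}$ takes this point to $S^{-1}XS$.
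This proves (1).
If $\|S^{-1}j(X)S\|<1$, then $S^{-1}\delta(X)S=\Psi(S^{-1}j(X)S)$ lies in $\fB_E$.
This proves (2).
\end{proof}

The following is a form of the extension theorem of Ball, Marx and Vinnikov \cite[Theorem 3.1]{BMV}; see also \cite{AM15}.
We include a proof, since it is short and we need operator valued functions on both sides.

\begin{thm}\label{thm:extension}
Let $\delta:\Omega\to\fB_E$ be a defining function, let $\cI$ be an injective operator space, and let $f:\Omega\to\fB_\cI$ be an nc map.
Then there is an nc map $\Phi:\fB_E\to\fB_\cI$ such that $f=\Phi\circ\delta$.
\end{thm}

\begin{proof}
We may assume that $E=B(H)$ and $\cI=B(K)$, because afterwards we can restrict $\Phi$ and compose it with a completely contractive idempotent.
Fix $X\in\Omega(n)$, and put $T=\delta(X)$ and $Y=f(X)$.
For $P\in M_n$ let
\[
\gamma_T(P)=P-TPT^*,\qquad \gamma_Y(P)=P-YPY^* .
\]
The map $\gamma_T$ preserves adjoints, and it is injective because $\|T\|<1$.

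Suppose that $\gamma_T(P)\geq0$.
Then $P$ is selfadjoint.
If its least eigenvalue $\lambda$ were negative, then $P\geq TPT^*\geq\lambda\|T\|^2>\lambda$, which is absurd.
Hence $P\geq0$.
For $\varepsilon>0$ and $S=(P+\varepsilon)^{1/2}$ we have $\gamma_T(S^2)>0$, which says that $\|S^{-1}TS\|<1$.
Therefore $S^{-1}XS\in\Omega$, and so $\|S^{-1}YS\|<1$.
Letting $\varepsilon\to0$, we find that $\gamma_Y(P)\geq0$.
The same argument applies to $X\oplus\cdots\oplus X$.
Thus $\gamma_Y\circ\gamma_T^{-1}$ is completely positive on $\gamma_T(M_n)$.

The selfadjoint space $\gamma_T(M_n)$ contains $1-TT^*>0$, so it becomes an operator system after multiplication on both sides by $(1-TT^*)^{-1/2}$.
By the theorems of Arveson and Stinespring, there are a unital $*$-representation $\rho$ of $B(H)$ on a Hilbert space $L$ and an operator $V:\C^n\otimes K\to\C^n\otimes L$ such that $\gamma_Y(P)=V^*\rho(\gamma_T(P))V$.
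Equivalently,
\[
MPM^*=NPN^*\quad(P\in M_n),\qquad\text{where } M=\begin{bmatrix}V^*\rho(T)&1\end{bmatrix},\quad N=\begin{bmatrix}V^*&Y\end{bmatrix}.
\]
Regard $M$ and $N$ as operators on $\C^n\otimes(L\oplus K)$, and let $M_i$ and $N_i$ be their restrictions to the $i$th copy of $L\oplus K$.
Taking for $P$ the matrix units gives $M_iM_k^*=N_iN_k^*$ for all $i,k$.
Hence there is a partial isometry $C=(c_{rs})_{r,s=1}^2$ on $L\oplus K$ with $M_iC=N_i$ for all $i$; that is, $MC=N$.

For $R\in\fB(H)$ define
\[
v(R)=c_{21}(1-\rho(R)c_{11})^{-1},\qquad \Phi_X(R)=c_{22}+v(R)\rho(R)c_{12}.
\]
These are the unique solutions of the equation $\begin{bmatrix}v\rho(R)&1\end{bmatrix}C=\begin{bmatrix}v&\Phi_X(R)\end{bmatrix}$.
Consequently $\Phi_X(T)=Y$, and
\[
vv^*+\Phi_X(R)\Phi_X(R)^*\leq v\rho(RR^*)v^*+1\leq vv^*+1 .
\]
Thus $\Phi_X$ is an nc map on $\fB(H)$, bounded by $1$, which has the required value at $\delta(X)$.

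The nc maps $\fB(H)\to\M(B(K))$ bounded by $1$ form a compact set in the topology of pointwise weak-$*$ convergence.
By taking direct sums of points, we see that the closed subsets $\{\Phi:\Phi(\delta(X))=f(X)\}$, $X\in\Omega$, have the finite intersection property.
A map in their intersection takes values in $\fB(K)$, by Lemma \ref{lem:basic}(1).
\end{proof}

\section{The envelope of a noncommutative set}\label{sec:envelope}

\begin{dfn}
An {\em envelope} of an nc set $\Omega$ is a defining function $j:\Omega\to\fB_\cI$, where $\cI$ is an injective TRO, with the following {\em rigidity} property: if $\Phi:\fB_\cI\to\fB_\cI$ is an nc map and $\Phi\circ j=j$, then $\Phi=\id$.
\end{dfn}

\subsection{Sections of complete contractions}

We first show that a linear map which has an nc section is multiplicative on the entries of that section, however nonlinear the section may be.

\begin{lem}\label{lem:mult}
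Let $\cI$ be a TRO, let $\pi:B(H)\to\cI$ be a complete contraction, and let $\Psi:\fB_\cI\to\fB(H)$ be an nc map such that $\Psi(0)=0$ and $\pi\circ\Psi=\id$.
Then
\[
\pi(xt^*y)=\pi(x)\pi(t)^*\pi(y)\qquad\text{for all } x,y\in Z(\Psi)\text{ and } t\in B(H).
\]
\end{lem}

\begin{proof}
Let $\cI\subseteq B(K_0,H_0)$ be nondegenerate, and write $\pi(t)=V^*\rho(t)W$ as in (T3).
Fix $Y\in\fB_\cI(n)$ and put $T=\Psi(Y)$.
Let $R$ be a rectangular matrix over $\cI$ with $\|YY^*+RR^*\|<1$.
Then
\[
\Psi\begin{pmatrix}Y&R\\0&0\end{pmatrix}=\begin{pmatrix}T&R'\\0&0\end{pmatrix},
\]
where $\pi(R')=R$ and $TT^*+R'R'^*\leq1$.
Since $V^*\rho(R'R'^*)V\geq RR^*$, we obtain
\begin{equation}\label{eq:room}
V^*\rho(TT^*)V\leq1-RR^* .
\end{equation}
For a finite row $s$ over $\cI$, the row $r=(1+ss^*)^{-1/2}s$ has entries in $\cI$ and norm less than one.
As $s$ grows by concatenation, $rr^*=ss^*(1+ss^*)^{-1}$ increases strongly to the identity of $H_0$, by nondegeneracy.
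We may take $R=(1-YY^*)^{1/2}(r\oplus\cdots\oplus r)$ in \eqref{eq:room}.
In the limit,
\[
V^*\rho(TT^*)V\leq YY^* .
\]
So every vector of the form $\eta=\rho(T)^*V\xi$ satisfies $\|\eta\|\leq\|Y^*\xi\|=\|W^*\eta\|$.
As $W$ is a contraction, this forces $\eta=WW^*\eta$.
In other words, $\rho(T)^*V=WY^*$.
The same argument, with columns in place of rows and with the points $\left(\begin{smallmatrix}0&R\\0&Y\end{smallmatrix}\right)$, gives $\rho(T)W=VY$.

The entries of $T$ therefore lie in the closed subspace
\[
\cZ=\{x\in B(H):\rho(x)W=V\pi(x)\text{ and }\rho(x)^*V=W\pi(x)^*\}.
\]
For $x,y\in\cZ$ and $t\in B(H)$ we have
\[
\pi(xt^*y)=V^*\rho(x)\rho(t)^*\rho(y)W=\pi(x)W^*\rho(t)^*V\pi(y)=\pi(x)\pi(t)^*\pi(y).
\]
If also $t\in\cZ$, then $\rho(xt^*y)W=V\pi(x)\pi(t)^*\pi(y)$ and $\rho(xt^*y)^*V=W\pi(y)^*\pi(t)\pi(x)^*$, so $xt^*y\in\cZ$.
Thus $\cZ$ is a TRO, and it contains $Z(\Psi)$.
\end{proof}

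\subsection{Existence}

\begin{thm}\label{thm:existence}
Let $\delta:\Omega\to\fB(H)$ be a defining function.
There exist $a\in B(H)$ with $\|a\|<1$, an injective TRO $\cI$, and a surjective complete contraction $\pi:B(H)\to\cI$, such that the following hold for $\delta_0=m_{-a}\circ\delta$.
\begin{enumerate}[(i)]
\item The map $j=\pi\circ\delta_0$ is an envelope of $\Omega$.
\item $\pi(xt^*y)=\pi(x)\pi(t)^*\pi(y)$ for $x,y\in Z(\delta_0)$ and $t\in B(H)$.
In particular, $\pi$ is a ternary homomorphism on $Z(\delta_0)$.
\item $\|j(X)\|=\|\delta_0(X)\|$ for all $X\in\Omega$.
\end{enumerate}
If $x_0$ is a scalar point of $\Omega$, one may take $a=\delta(x_0)$.
If $Z\subseteq B(H)$ is an injective TRO containing $Z(\delta)$, one may arrange that $a\in Z$ and $\pi(Z)=\cI$.
\end{thm}

\begin{proof}
{\bf Step 1: a minimal retraction.}
Let $\Sigma$ be the set of nc maps $\Phi:\fB(H)\to\fB(H)$ such that $\Phi\circ\delta=\delta$.
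It is convex, it contains the identity, and it is closed under composition.
It is compact in the topology of pointwise weak-$*$ convergence, since by Lemma \ref{lem:basic}(1) a limit of its members still takes values in the open ball.
For fixed $\Psi$, the map $\Phi\mapsto\Phi\circ\Psi$ is affine and continuous.

By Zorn's lemma there is a minimal nonempty closed set $\cL\subseteq\Sigma$ with $\Sigma\circ\cL\subseteq\cL$.
For each $\Theta\in\cL$, minimality gives $\cL=\Sigma\circ\Theta$, so $\cL$ is convex.
By the Markov--Kakutani theorem, the set $\{\Xi\in\cL:\Xi\circ\Theta=\Xi\}$ is nonempty.
It is closed and invariant under composition with $\Sigma$ on the left, so it is all of $\cL$.
Thus $\Xi\circ\Theta=\Xi$ for all $\Xi,\Theta\in\cL$.
Choose any $\Psi\in\cL$.
Then
\begin{equation}\label{eq:minimal}
\Psi\circ\Phi\circ\Psi=\Psi\qquad\text{for all }\Phi\in\Sigma,
\end{equation}
and in particular $\Psi\circ\Psi=\Psi$.

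If $Z$ is given, then a completely contractive idempotent $p$ onto $Z$ belongs to $\Sigma$.
In that case we replace $\Psi$ by $p\circ\Psi\in\cL$, so that $\Psi$ takes values in $\fB_Z$.

Let $a$ be a scalar fixed point of $\Psi$.
We may take $a=\Psi(0)$, or $a=\delta(x_0)$ if $x_0$ is given.
The map $\delta_0=m_{-a}\circ\delta$ is a defining function by Lemma \ref{lem:stable}(2).
Replace $\Sigma$ and $\Psi$ by $m_{-a}\circ\Sigma\circ m_a$ and $m_{-a}\circ\Psi\circ m_a$.
Now $\Psi(0)=0$, the set $\Sigma$ consists of the nc self-maps $\Phi$ with $\Phi\circ\delta_0=\delta_0$, and \eqref{eq:minimal} still holds.
If $Z$ is given, then $a\in Z$, so $\Psi$ still takes values in $\fB_Z$.

\smallskip
\noindent{\bf Step 2: the range of $\Psi$ is a graph over a ball.}
Put $\pi=D\Psi(0)$.
This is a completely contractive idempotent.
Its range $\cI$ is injective, and by (T1) we may regard $\cI$ as a TRO; its ternary product need not be that of $B(H)$.
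If $Z$ is given, then $\cI\subseteq Z$, and hence $\pi(Z)=\cI$.
Lemma \ref{lem:basic}(3) shows that
\begin{equation}\label{eq:section}
\pi(\Psi(Y))=Y\qquad\text{for all }Y\in\fB_\cI .
\end{equation}
We claim that also
\begin{equation}\label{eq:graph}
\Psi\circ\pi\circ\Psi=\Psi .
\end{equation}
Fix $X\in\fB(H)$, and consider $u(t)=\Psi(tX)$ and $v(t)=\Psi(\pi(u(t)))$.
These functions are holomorphic near the closed unit disc and vanish at $0$.
Their values are fixed by $\Psi$, and $\pi\circ v=\pi\circ u$ by \eqref{eq:section}.
If $u\neq v$, write $v(t)-u(t)=t^kR+O(t^{k+1})$ with $R\neq0$.
Then $\pi(R)=0$.
On the segment from $u(t)$ to $v(t)$ the derivative of $\Psi$ is $\pi+O(t)$.
Therefore
\[
v(t)-u(t)=\Psi(v(t))-\Psi(u(t))=t^k\pi(R)+O(t^{k+1})=O(t^{k+1}),
\]
a contradiction.
This proves \eqref{eq:graph}.

\smallskip
\noindent{\bf Step 3: conclusion.}
Let $j=\pi\circ\delta_0$.
Since $\Psi\circ\delta_0=\delta_0$, equation \eqref{eq:graph} gives $\Psi\circ j=\delta_0$.
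Hence $j$ is a defining function, by Lemma \ref{lem:stable}(2), and (iii) follows from Lemma \ref{lem:basic}(2).
Moreover $Z(\delta_0)\subseteq Z(\Psi|_{\fB_\cI})$, so (ii) follows from \eqref{eq:section} and Lemma \ref{lem:mult}.

It remains to prove rigidity.
Let $\Phi$ be an nc self-map of $\fB_\cI$ with $\Phi\circ j=j$.
Then $\Psi\circ\Phi\circ\pi\in\Sigma$, so \eqref{eq:minimal} yields $\Psi\circ\Phi\circ\pi\circ\Psi=\Psi$.
Restrict this identity to $\fB_\cI$ and apply $\pi$ to both sides.
By \eqref{eq:section}, we get $\Phi=\id$.
\end{proof}

\subsection{Uniqueness and extension of biholomorphisms}

\begin{thm}\label{thm:main}
Let $j:\Omega\to\fB_\cI$ and $j':\Omega'\to\fB_{\cI'}$ be envelopes, and let $G:\Omega\to\Omega'$ be an nc biholomorphism.
There is a unique nc map $\varphi:\fB_\cI\to\fB_{\cI'}$ such that
\[
j'\circ G=\varphi\circ j,
\]
and $\varphi$ is a M\"obius map.
In particular, the envelope of an nc set is unique up to a M\"obius map.
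\end{thm}

\begin{proof}
Theorem \ref{thm:extension} provides nc maps $\varphi$ and $\psi$ between the two balls with $\varphi\circ j=j'\circ G$ and $\psi\circ j'=j\circ G^{-1}$.
Then $\psi\circ\varphi\circ j=j$ and $\varphi\circ\psi\circ j'=j'$.
By rigidity, every admissible $\varphi$ is the inverse of $\psi$.
Lemma \ref{lem:mobius} completes the proof.
\end{proof}

Note that $j'\circ G$ is itself an envelope of $\Omega$, by Lemma \ref{lem:stable}(1).
When there is a scalar point, the envelope has the following universal property.

\begin{cor}\label{cor:based}
Let $x_0\in\Omega(1)$, and let $j:\Omega\to\fB_\cI$ be an envelope with $j(x_0)=0$.
For every defining function $\delta:\Omega\to\fB(H)$ with $\delta(x_0)=0$, there is a surjective complete contraction $\pi:B(H)\to\cI$ such that $j=\pi\circ\delta$ and
\[
\pi(xt^*y)=\pi(x)\pi(t)^*\pi(y),\qquad x,y\in Z(\delta),\ t\in B(H).
\]
Furthermore, $\|j(X)\|=\|\delta(X)\|$ for all $X\in\Omega$.
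\end{cor}

\begin{proof}
Apply Theorem \ref{thm:existence} with $a=0$.
By Theorem \ref{thm:main}, the resulting envelope differs from $j$ by a M\"obius map that fixes $0$, that is, by a ternary isomorphism.
\end{proof}

Thus $Z(j)$ is a quotient of $Z(\delta)$ for every normalized defining function $\delta$.
For $\Omega=\fB_E$ and linear $\delta$, this is the universal property of Hamana's triple envelope \cite{Ham99}.

\section{The isomorphism problem for subvarieties of operator balls}\label{sec:varieties}

\subsection{Completely isometric isomorphisms}

In this section $E$ and $F$ are finite dimensional operator spaces.
For an nc variety $\fV\subseteq\fB_E$, let $H^\infty(\fV)$ be the operator algebra of bounded nc maps $\fV\to\M_1$, with the supremum norm.
It is a dual space, in which a bounded net converges weak-$*$ exactly when it converges pointwise \cite[Section 3]{SaSh2}.
By \cite[Theorem 3.2]{SSSS}, its weak-$*$ continuous unital representations on $\C^n$ are the maps $f\mapsto S^{-1}f(X)S$, where $X\in\fV(n)$ and $S$ is invertible.

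The equivalence of (i) and (ii) below is essentially due to Sampat and Shalit \cite{SaSh2}, and for the row ball it goes back to \cite{SSS}.
The new part is (iii).

\begin{thm}\label{thm:iso}
Let $\fV\subseteq\fB_E$ and $\fW\subseteq\fB_F$ be nc varieties, with envelopes $j:\fV\to\fB_\cI$ and $j':\fW\to\fB_{\cI'}$.
The maps $j$ and $j'$ are injective, and the following are equivalent.
\begin{enumerate}[(i)]
\item There is a weak-$*$ continuous completely isometric isomorphism $\alpha:H^\infty(\fV)\to H^\infty(\fW)$.
\item There is an nc biholomorphism $G:\fW\to\fV$.
\item There is a M\"obius map $\varphi:\fB_{\cI'}\to\fB_\cI$ such that $\varphi(j'(\fW))=j(\fV)$.
\end{enumerate}
The objects in the three statements correspond bijectively, through $\alpha(f)=f\circ G$ and $j\circ G=\varphi\circ j'$.
\end{thm}

\begin{proof}
Embed $E$ in $B(H)$.
By Theorem \ref{thm:extension} there is an nc map $\Psi:\fB_\cI\to\fB(H)$ with $\Psi\circ j=\id_\fV$, and likewise for $j'$.
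Hence $j$ and $j'$ are injective.
Given $\varphi$ as in (iii), the map $G=\Psi\circ\varphi\circ j'$ is an nc bijection of $\fW$ onto $\fV$, whose inverse has the same form.
Given $G$, Theorem \ref{thm:main} produces a unique $\varphi$.
Composition with $G$ is a completely isometric isomorphism that preserves bounded pointwise convergence, so it is weak-$*$ continuous.

Now let $\alpha$ be as in (i).
The inclusion map $z$ of $\fV$ is an element of $H^\infty(\fV)\otimes_{\min}E$ of norm at most one.
So $G=(\alpha\otimes\id)(z)$ is an nc map $\fW\to\M(E)$ bounded by $1$.
Fix $W\in\fW$ and put $X=G(W)$.
The representation $f\mapsto\alpha(f)(W)$ is weak-$*$ continuous, and therefore $X$ is similar to a point of $\fV$.
In particular, there is a scalar matrix $Q>0$ with $Q-XQX^*>0$.
For small $t>0$, the matrix $P=1-tQ$ is positive and $P^{-1/2}WP^{1/2}\in\fW$.
Applying $G$, we get $P-XPX^*\geq0$, that is,
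\[
1-XX^*\geq t(Q-XQX^*)>0 .
\]
Thus $X\in\fV$ and $\alpha(f)(W)=f(X)$.
The inverse of $\alpha$ is weak-$*$ continuous as well, so it too is composition with an nc map.
Testing on the coordinate functions shows that this map is the inverse of $G$.
\end{proof}

\subsection{Two cases in which the envelope is explicit}

Let $Z=M_{p,q}$ be the space of $p\times q$ matrices.
Call an nc variety $\fV\subseteq\fB_Z$ {\em nondegenerate} if it is not contained in $m_a(\fB_Y)$ for any proper sub-TRO $Y\subset Z$ and any $a\in\fB_Z(1)$.

\begin{cor}\label{cor:matrix}
Let $\fV\subseteq\fB_{M_{p,q}}$ and $\fW\subseteq\fB_{M_{p',q'}}$ be nondegenerate nc varieties.
Every nc biholomorphism of $\fW$ onto $\fV$ extends to a M\"obius map between the ambient balls.
In particular, if such a biholomorphism exists, then $(p,q)=(p',q')$.
\end{cor}

\begin{proof}
Apply Theorem \ref{thm:existence} to the inclusion of $\fV$, with $Z=M_{p,q}$.
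Nondegeneracy gives $Z(\delta_0)=Z$.
So $\pi|_Z$ is a ternary homomorphism onto $\cI$, and it is nonzero by part (iii) of that theorem.
Its kernel is invariant under left and right multiplication by matrices, hence is zero.
Thus $j$ is the restriction of a biholomorphism $\fB_Z\to\fB_\cI$, and the inclusion of $\fV$ is an envelope.
The same holds for $\fW$, and Theorem \ref{thm:main} applies.
\end{proof}

\begin{remark}
The row ball is the case $p=1$, in which every subspace is a sub-TRO.
A variety there is nondegenerate in the smallest set $m_a(\fB_Y)$ that contains it, and a M\"obius map between two such sets extends to an automorphism of $\fB_d$.
So Corollary \ref{cor:matrix} gives another proof of the theorem of Belinschi and Shamovich \cite[Theorem A]{BS}.
\end{remark}

Let $I(E)$ denote the injective envelope of $E$.
It is an injective TRO containing $E$, and the identity is the only complete contraction on $I(E)$ that fixes $E$ pointwise \cite[Chapter 4]{BLM}.
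For injective $E$ and $F$, the next result is the extension theorem of Sampat and Shalit \cite{SaSh1}.

\begin{cor}\label{cor:homog}
Let $\fV\subseteq\fB_E$ and $\fW\subseteq\fB_F$ be zero sets of homogeneous polynomials of degree at least two.
Every nc biholomorphism of $\fW$ onto $\fV$ extends to a M\"obius map of $\fB_{I(F)}$ onto $\fB_{I(E)}$.
\end{cor}

\begin{proof}
The variety $\fV$ contains $0$ and the points $\left(\begin{smallmatrix}0&x\\0&0\end{smallmatrix}\right)$ for $x\in\fB_E(1)$.
If an nc self-map $\Phi$ of $\fB_{I(E)}$ fixes these points, then $D\Phi(0)$ fixes $E$.
Hence $D\Phi(0)=\id$, and $\Phi=\id$ by Lemma \ref{lem:basic}.
So the inclusion $\fV\to\fB_{I(E)}$ is an envelope, and the same holds for $\fW$.
\end{proof}

\subsection{Examples}

\begin{example}
The ambient ball may be too large.
The variety $\{(X,X^2):\|X\|<1\}$ in the nc bidisc generates the TRO $\C\oplus\C$.
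It is biholomorphic to the nc disc, and its envelope is the projection on the first coordinate.
Thus the homomorphism $\pi$ need not be injective on $Z(\delta_0)$.
\end{example}

\begin{example}
The ambient ball may also be too small, even for a homogeneous variety.
Let $s$ be the nilpotent $3\times3$ Jordan block, let $E=\operatorname{span}\{1,s\}$, and let
\[
\fV=\{X_0\otimes1+X_1\otimes s\in\fB_E: X_1X_0^kX_1=0\text{ for all }k\geq0\}.
\]
For $-1<t<1$ and $X\in\fV$, put $R=(1+tX_0)^{-1}$.
Since $X_1RX_1=0$,
\[
m_t(X)=m_t(X_0)\otimes1+(1-t^2)RX_1R\otimes s\in\fV .
\]
So $m_t$ restricts to an automorphism of $\fV$.
The entries of the points of $\fV$ generate the simple TRO $M_3$, and therefore the inclusion $\fV\to\fB_{M_3}$ is an envelope, by Corollary \ref{cor:based}.
An nc self-map of $\fB_E$ extending $m_t|_\fV$ would extend further to $\fB_{M_3}$ by Theorem \ref{thm:extension}, and would then equal $m_t$.
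But $m_t(s/2)\notin E$ for $t\neq0$.
Hence, for $t\neq0$, this automorphism of $\fV$ does not extend to any nc self-map of $\fB_E$.
\end{example}

\section{Biholomorphisms of matrix convex domains}\label{sec:convex}

\subsection{Linear pencils and the Cayley transform}

A {\em matrix convex domain} is an open nc set $\Omega\subseteq\M_d$ such that $V^*XV\in\Omega$ whenever $X\in\Omega$ and $V$ is a scalar isometry of suitable size.
Such a set has scalar points, and the class is invariant under invertible affine maps of $\C^d$.
We say that $\Omega$ is {\em without complex lines} if $\Omega(1)$ contains no complex affine line.
Every bounded domain has this property.

For $A\in B(H)^d$ we write
\[
\Lambda_A(X)=\sum_{i=1}^dX_i\otimes A_i,\qquad \cD_A=\{X\in\M_d:1+\Lambda_A(X)+\Lambda_A(X)^*>0\}.
\]
When $H$ is finite dimensional, $\cD_A$ is an (open) {\em free spectrahedron}.

Let $\Lambda$ be an operator with $1+\Lambda$ invertible, and put $T=\Lambda(1+\Lambda)^{-1}$.
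Then
\[
1-TT^*=(1+\Lambda)^{-1}(1+\Lambda+\Lambda^*)(1+\Lambda^*)^{-1}.
\]
The operator $1+\Lambda$ is invertible whenever $1+\Lambda+\Lambda^*\geq0$.
Consequently, for every operator $\Lambda$,
\begin{equation}\label{eq:cayley}
1+\Lambda+\Lambda^*>0\quad\Longleftrightarrow\quad\Lambda=T(1-T)^{-1}\text{ for some $T$ with }\|T\|<1,
\end{equation}
and in that case $T=\Lambda(1+\Lambda)^{-1}$.
It follows that the {\em Cayley transform}
\[
C_A(X)=\Lambda_A(X)(1+\Lambda_A(X))^{-1}
\]
is a defining function for $\cD_A$.
It is continuous on $\ol{\cD_A}$, and has norm one at every boundary point.

\begin{lem}\label{lem:EW}
Every matrix convex domain $\Omega$ containing $0$ is of the form $\cD_B$, where $B$ is a direct sum of tuples of matrices.
If $\Omega$ is without complex lines, then $B_1,\ldots,B_d$ are linearly independent.
\end{lem}

\begin{proof}
By the separation theorem of Effros and Winkler \cite[Theorem 5.4]{EW}, for each $Y\notin\ol\Omega$ there is a tuple of matrices $B^Y$ such that $1+\Lambda_{B^Y}+\Lambda_{B^Y}^*$ is positive semidefinite on $\ol\Omega$ but not at $Y$.
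These tuples are uniformly bounded, since $\Omega(1)$ is a neighborhood of $0$.
If $B$ is their direct sum, then $\ol\Omega=\{X:1+\Lambda_B(X)+\Lambda_B(X)^*\geq0\}$.
Each level of $\Omega$ is open and convex, so $X\in\Omega$ if and only if $sX\in\ol\Omega$ for some $s>1$.
Hence $\Omega=\cD_B$.
Finally, if $x\in\C^d$ and $\Lambda_B(x)=0$, then $\C x\subseteq\Omega(1)$.
\end{proof}

In particular, an nc map $f$ from an open nc set into such a domain without complex lines is automatically holomorphic: $C_B\circ f$ is bounded, and $f$ is recovered from it by \eqref{eq:cayley}.

\subsection{The envelope of a matrix convex domain}

Let $\ell:\C^d\to B(K_0,H_0)$ be linear, and let $c\in B(H_0,K_0)$ be a contraction.
Consider the isometries
\[
u_c=\begin{pmatrix}c\\(1-c^*c)^{1/2}\end{pmatrix}:H_0\to K_0\oplus H_0,\qquad w=\begin{pmatrix}1\\0\end{pmatrix}:K_0\to K_0\oplus H_0 ,
\]
and let $A=A(\ell,c)$ be the tuple on $K_0\oplus H_0$ given by $\Lambda_A(x)=u_c\,\ell(x)\,w^*$.
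Since $w^*u_c=c$, the Neumann series and \eqref{eq:cayley} show that
\begin{equation}\label{eq:model}
\ell(X)=J(1-cJ)^{-1},\ \ \|J\|<1\quad\Longrightarrow\quad X\in\cD_A\ \text{ and }\ C_A(X)=u_cJw^* .
\end{equation}

\begin{prop}\label{prop:convex_env}
Let $\Omega$ be a matrix convex domain without complex lines, with $0\in\Omega$.
Let $j:\Omega\to\fB_\cI$ be an envelope with $j(0)=0$, where $\cI\subseteq B(K_0,H_0)$, and put $\ell=Dj(0)$.
Then $\ell$ is injective, and there is a contraction $c\in B(H_0,K_0)$ such that
\begin{equation}\label{eq:straight}
\ell(X)=j(X)(1-cj(X))^{-1}\qquad\text{for all }X\in\Omega .
\end{equation}
Moreover, $\Omega=\cD_{A(\ell,c)}$.
\end{prop}

\begin{proof}
Write $\Omega=\cD_B$ as in Lemma \ref{lem: EW}, with $B$ acting on $H$.
By Theorem \ref{thm:extension}, $C_B=\Psi\circ j$ for some nc map $\Psi$.
Differentiating at $0$ gives $\Lambda_B=D\Psi(0)\circ\ell$, so $\ell$ is injective.

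Let $\pi$ be the map that Corollary \ref{cor:based} associates with $\delta=C_B$.
Then $j=\pi\circ C_B$ and $\ell=\pi\circ\Lambda_B$.
Put $c=\pi(1)^*$, where $1$ is the identity operator on $H$.
Taking $t=1$ in that corollary, we obtain
\[
\pi(xy)=\pi(x)\,c\,\pi(y),\qquad x,y\in Z(C_B).
\]
The TRO $Z(C_B)$ contains each $B_i=\lim_{t\to0}t^{-1}C_B(te_i)$.
Applying $\pi$ to the identity $C_B=\Lambda_B-\Lambda_BC_B$ therefore gives $j=\ell-\ell cj$, which is \eqref{eq:straight}.

Let $A=A(\ell,c)$.
By \eqref{eq:model} and Corollary \ref{cor:based}, we have $\Omega\subseteq\cD_A$ and
\[
\|C_A(X)\|=\|j(X)\|=\|C_B(X)\|,\qquad X\in\Omega .
\]
By continuity, $\|C_A\|=1$ on $\partial\Omega$.
So $\partial\Omega$ does not meet $\cD_A$.
The levels of $\cD_A$ are connected, and hence $\Omega=\cD_A$.
\end{proof}

In other words, a convex realization of an nc set is determined, up to affine maps, by a single contraction $c$.
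It remains to compare two of them.

\subsection{Convexotonic maps}

Let $*$ be an associative bilinear product on $\C^d$, and let $\cR$ be the unitization of the algebra $(\C^d,*)$.
We view $M_n(\C^d)$ as a subalgebra of $M_n(\cR)$.
The {\em convexotonic map} of $*$ is
\[
q_*(X)=X*(1-X)^{-1}=X+X*X+X*X*X+\cdots ,
\]
defined wherever $1-X$ is invertible, the expansion being valid near $0$.
It is an nc rational map, with rational inverse $Y\mapsto Y*(1+Y)^{-1}$.
If $e_i*e_k=\sum_s(\Xi_k)_{is}e_s$, then $q_*(x)=x(I-\sum_k\Xi_kx_k)^{-1}$, which is the form used in \cite{AHKM}.

A biholomorphism between open nc sets preserves the number of variables and has an invertible derivative.
So the normalization in the next theorem can always be achieved by affine maps.

\begin{thm}\label{thm:convex}
Let $\Omega,\Omega'\subseteq\M_d$ be matrix convex domains without complex lines, both containing $0$.
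Let $f:\Omega\to\Omega'$ be an nc biholomorphism with $f(0)=0$ and $Df(0)=\id$.
Then there exist a Hilbert space $\cH$, a linearly independent tuple $A\in B(\cH)^d$, a unitary $U\in B(\cH)$ and an associative product $*$ on $\C^d$, such that
\begin{equation}\label{eq:structure}
\Lambda_A(x)(U-1)\Lambda_A(y)=\Lambda_A(x*y),\qquad x,y\in\C^d,
\end{equation}
and
\[
\Omega=\cD_A,\qquad\Omega'=\cD_{UA},\qquad f=q_*\ \text{ on all of }\Omega .
\]
If $\Omega$ or $\Omega'$ is a free spectrahedron, then $\cH$ may be chosen finite dimensional.
\end{thm}

\begin{proof}
Let $j:\Omega\to\fB_\cI$ be an envelope with $j(0)=0$, where $\cI\subseteq B(K_0,H_0)$.
Then $j\circ f^{-1}$ is an envelope of $\Omega'$, and both envelopes have the same derivative $\ell$ at $0$.
Apply Proposition \ref{prop:convex_env} to each of them.
We obtain contractions $c$ and $c'$ such that, for $X\in\Omega$ and $J=j(X)$,
\[
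\ell(X)=J(1-cJ)^{-1},\qquad \ell(f(X))=J(1-c'J)^{-1}.
\]
With $k=c'-c$, the resolvent identity gives
\begin{equation}\label{eq:resolvent}
\ell(f(X))-\ell(X)=\ell(X)\,k\,\ell(f(X))=\ell(f(X))\,k\,\ell(X).
\end{equation}
For $x,y\in\C^d$ and small $t$, substitute
\[
X=t\begin{pmatrix}0&x&0\\0&0&y\\0&0&0\end{pmatrix}
\]
in \eqref{eq:resolvent}, and read off the coefficient of $t^2$ in the upper right entry.
It follows that $\ell(x)k\ell(y)\in\ell(\C^d)$.
Since $\ell$ is injective, the formula
\[
\ell(x*y)=\ell(x)\,k\,\ell(y)
\]
defines an associative product on $\C^d$.
Now \eqref{eq:resolvent} reads $f(X)-X=X*f(X)=f(X)*X$.
This says that $1+f(X)$ is the inverse of $1-X$ in $M_n(\cR)$, so $f(X)=q_*(X)$.

Let $\cH=K_0\oplus H_0$ and $A=A(\ell,c)$.
The isometry $u_c$ is the first column of the unitary
\[
U_c=\begin{pmatrix}c&(1-cc^*)^{1/2}\\(1-c^*c)^{1/2}&-c^*\end{pmatrix}:H_0\oplus K_0\to\cH .
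\]
Thus $U=U_{c'}U_c^*$ satisfies $Uu_c=u_{c'}$, and so $UA=A(\ell,c')$.
By Proposition \ref{prop:convex_env}, $\Omega=\cD_A$ and $\Omega'=\cD_{UA}$.
Equation \eqref{eq:structure} holds because $w^*(U-1)u_c=k$.

Finally, if one of the domains is a free spectrahedron, then its Cayley transform is matrix valued, and $\cI$ is finite dimensional by Corollary \ref{cor:based}.
We may then take $K_0$ and $H_0$ to be finite dimensional.
\end{proof}

The converse is elementary; for matrices it appears in \cite{AHKM}.

\begin{prop}\label{prop:converse}
Suppose that a linearly independent tuple $A$, a unitary $U$ and a product $*$ satisfy \eqref{eq:structure}.
Then $q_*$ is an nc biholomorphism of $\cD_A$ onto $\cD_{UA}$.
\end{prop}

\begin{proof}
The nc map
\[
C_A(1-UC_A)^{-1}=\Lambda_A\big(1-(U-1)\Lambda_A\big)^{-1}
\]
is holomorphic on $\cD_A$, and equals $\Lambda_A\circ q_*$ near $0$.
By the identity theorem it equals $\Lambda_A\circ f$ for an nc map $f$ on $\cD_A$, and $1+f(X)$ is the inverse of $1-X$ throughout $\cD_A$.
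So $f=q_*$.
By \eqref{eq:cayley}, $f$ maps into $\cD_{UA}$ and $C_{UA}\circ f=UC_A$.
The pair $(UA,U^*)$ satisfies \eqref{eq:structure} with the product $-x*y$.
Hence there is an nc map $g:\cD_{UA}\to\cD_A$ with $C_A\circ g=U^*C_{UA}$.
Both Cayley transforms are injective, so $g=f^{-1}$.
\end{proof}

Specializing to matrices, we obtain the statement conjectured in \cite{AHKM}.

\begin{cor}\label{cor:AHKM}
Up to invertible affine maps, the nc biholomorphisms between free spectrahedra without complex lines are exactly the convexotonic maps $q_*:\cD_A\to\cD_{UA}$, where $A$ is a linearly independent tuple of matrices and $U$ is a unitary matrix satisfying \eqref{eq:structure}.
In particular, every nc biholomorphism between bounded free spectrahedra is of this form, and is birational.
\end{cor}

\section{Algebras of continuous functions}\label{sec:continuous}

For a bounded matrix convex domain $\Omega$, let $A(\Omega)$ be the closure of the free polynomials in the algebra $H^\infty(\Omega)$ of bounded nc maps $\Omega\to\M_1$.
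Its elements extend continuously to $\ol\Omega$.

\begin{thm}\label{thm:cont}
Let $\Omega\subseteq\M_d$ and $\Omega'\subseteq\M_e$ be bounded matrix convex domains.
The completely isometric isomorphisms $A(\Omega')\to A(\Omega)$ are exactly the maps $g\mapsto g\circ f$, where $f:\Omega\to\Omega'$ is an nc biholomorphism.
Consequently, such an isomorphism exists if and only if $d=e$ and the two domains are affine images of $\cD_A$ and $\cD_{UA}$, for some linearly independent tuple $A$ and unitary $U$ satisfying \eqref{eq:structure}.
\end{thm}

\begin{proof}
We may assume that both domains contain $0$.
Let $\alpha:A(\Omega')\to A(\Omega)$ be a completely isometric isomorphism, and put $f=(\alpha(z_1),\ldots,\alpha(z_e))$.
Write $\Omega'=\cD_B$ as in Lemma \ref{lem:EW}.
A unital complete isometry preserves the property that a matrix over the algebra has positive real part.
Applying this to $\frac12+\Lambda_{B'}(z)$, for each matrix summand $B'$ of $B$, we see that $f(\ol\Omega)\subseteq\ol{\Omega'}$.
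Then $\alpha(g)=g\circ f$ for polynomials $g$, and hence for all $g$.
The same applies to $\alpha^{-1}$, so $f$ is a homeomorphism of $\ol\Omega$ onto $\ol{\Omega'}$ with an nc inverse.
By invariance of domain, $d=e$ and $f(\Omega)=\Omega'$.

Conversely, let $f$ be an nc biholomorphism.
By symmetry, it is enough to show that its components lie in $A(\Omega)$.
By Theorem \ref{thm:convex}, we may assume that $f=q_*$.
Let $z\in A(\Omega)\otimes\cR$ be the inclusion map of $\Omega$.
For $0\leq t\leq1$, the element $1-tz$ is invertible in the Banach algebra $H^\infty(\Omega)\otimes\cR$, with inverse $X\mapsto1+f(tX)$; here we use the boundedness of $\Omega'$.
The set of $t$ for which the inverse belongs to the closed subalgebra $A(\Omega)\otimes\cR$ is open and closed in $[0,1]$, and it contains $0$.
So it contains $1$, as required.
The last assertion follows from Theorem \ref{thm:convex} and Proposition \ref{prop:converse}.
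\end{proof}

\section{Connection to polynomial matrix inequalities}\label{sec:poly}

Let $\delta$ be a matrix of free polynomials in $d$ variables with $\delta(0)=0$.
The {\em polynomial polyhedron} $\Omega_\delta$ is the nc set whose $n$th level is the connected component of $0$ in $\{X\in M_n^d:\|\delta(X)\|<1\}$.

The map $\delta$ is a defining function for $\Omega_\delta$.
Indeed, suppose that $X\in\Omega_\delta$ and $\|S^{-1}\delta(X)S\|<1$.
The matrices $P_t=(1-t)+tSS^*$ satisfy $P_t-\delta(X)P_t\delta(X)^*>0$ for $0\leq t\leq1$, so the path $P_t^{-1/2}XP_t^{1/2}$ stays in $\Omega_\delta$.
Its endpoint is unitarily equivalent to $S^{-1}XS$, and the unitary group is connected.

By Theorem \ref{thm:existence}, $\Omega_\delta$ has an envelope $j=\pi\circ\delta$, with values in the ball of a TRO $\cI\subseteq B(K_0,H_0)$, where $K_0$ and $H_0$ are finite dimensional.
Thus $j$ is again a matrix of free polynomials.
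If $\Omega_\delta$ is bounded, then Theorem \ref{thm:extension}, applied to a small multiple of the row of coordinate functions, gives a bounded nc map
\begin{equation}\label{eq:leftinv}
\Theta:\fB_{B(K_0,H_0)}\to\M_d\qquad\text{with}\qquad\Theta\circ j=\id .
\end{equation}
Hence $j$, and therefore every envelope of $\Omega_\delta$, has an injective derivative at each scalar point.

\begin{thm}\label{thm:algebraic}
Let $f:\Omega_\delta\to\Omega_\varepsilon$ be an nc biholomorphism between bounded polynomial polyhedra in $\M_d$.
Then $f$ is algebraic, in the following sense.
There are a $d$-tuple $p$ of free polynomials and a $d$-tuple $r$ of nc rational functions defined on $\Omega_\varepsilon$, such that
\[
r\circ f=p\qquad\text{and}\qquad Dr(f(0))=\id .
\]
If $f(0)=0$, then $r$ may be taken to be polynomial.
\end{thm}

\begin{proof}
Let $y_0=f(0)$ and $b=\varepsilon(y_0)$.
By Theorem \ref{thm:existence}, $\Omega_\varepsilon$ has an envelope $j'=\pi'\circ m_{-b}\circ\varepsilon$.
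It is rational, it is polynomial if $y_0=0$, and it vanishes at $y_0$.
By Theorem \ref{thm:main} and Lemma \ref{lem:mobius}, $j'\circ f=\theta\circ j$ for a linear map $\theta$.
Let $\lambda$ be a linear left inverse of $Dj'(y_0)$, and take $r=\lambda\circ j'$ and $p=\lambda\circ\theta\circ j$.
\end{proof}

\begin{example}
One cannot replace ``algebraic'' by ``rational''.
Let $d=1$ and $\varepsilon(x)=x+x^2/5$.
The inverse branch $f(x)=\frac52\big(\sqrt{1+4x/5}-1\big)$ is holomorphic for $|x|<5/4$, so it maps the nc disc into $\Omega_\varepsilon$.
By the identity theorem, $f\circ\varepsilon=\id$ on $\Omega_\varepsilon$.
Thus $\Omega_\varepsilon$ is bounded, and $f$ is an nc biholomorphism of the nc disc onto it.
\end{example}

We end by determining which polyhedra can be made convex.

\begin{thm}\label{thm:convexify}
Let $\Omega_\delta\subseteq\M_d$ be a bounded polynomial polyhedron, with envelope $j$ as above.
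The following are equivalent.
\begin{enumerate}[(i)]
\item $\Omega_\delta$ is nc biholomorphic to a matrix convex domain without complex lines.
\item There is a contraction $c\in B(H_0,K_0)$ such that the Taylor coefficients of the nc rational function $j(1-cj)^{-1}$ span a space of dimension $d$.
\end{enumerate}
In this case, every nc biholomorphism as in (i) is rational, and its image is an affine image of a free spectrahedron.
\end{thm}

\begin{proof}
Put $\ell=Dj(0)$.
Let $f:\Omega_\delta\to\Omega'$ be a biholomorphism as in (i), normalized so that $f(0)=0$ and $Df(0)=\id$.
Proposition \ref{prop:convex_env}, applied to the envelope $j\circ f^{-1}$, gives a contraction $c$ such that
\begin{equation}\label{eq:convexify}
\ell\circ f=j(1-cj)^{-1}
\end{equation}
and $\Omega'=\cD_{A(\ell,c)}$.
This proves (ii) and the last assertion.

Conversely, assume (ii).
The span in question contains $\ell(\C^d)$, and hence equals it.
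So \eqref{eq:convexify} defines an nc map $f$ on $\Omega_\delta$, with $f(0)=0$ and $Df(0)=\id$.
Let $A=A(\ell,c)$, and define $h:\cD_A\to\fB_{B(K_0,H_0)}$ by $h(Y)=u_c^*C_A(Y)w$.
By \eqref{eq:model}, $f$ maps into $\cD_A$ and $h\circ f=j$.
Let $\Theta$ be as in \eqref{eq:leftinv}, and put $g=\Theta\circ h$, so that $g\circ f=\id$.
By Theorem \ref{thm:extension}, there is a strictly contractive nc map $\Psi$ on $\fB_{B(K_0,H_0)}$ with $\Psi\circ j=\delta$.
The identity $\delta\circ g=\Psi\circ h$ holds on the range of $f$, which contains a neighborhood of $0$ at each level.
Therefore it holds on all of $\cD_A$.
As the levels of $\cD_A$ are connected, $g$ maps $\cD_A$ into $\Omega_\delta$.
Finally, $f\circ g=\id$ on the range of $f$, and hence on $\cD_A$.
\end{proof}

\end{document}
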